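\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\p}{\partial}
\newcommand{\bp}{\bar\partial}
\newcommand{\D}{\mathrm{D}}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sq}{\mathsf{q}}
\newcommand{\sd}{\mathsf{d}}
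\newcommand{\sm}{\mathsf{m}}

\begin{document}
\title{\bf The Sobolev Threshold for Classical Solutions of the Free Boundary Problem in Ideal Compressible Magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study ideal compressible magnetohydrodynamics in dimension $d=2,3$ with a free boundary on which the total pressure vanishes and the Rayleigh--Taylor sign condition holds. We prove that compatible data in $H^s$, $s>(d+3)/2$, generate a classical solution. It is unique among Lipschitz solutions, keeps its regularity in a weighted anisotropic Sobolev space, and depends continuously on the data in that space. The exponent cannot be lowered: we construct data that lie in $H^s$ for every $s<(d+3)/2$ and admit no Lipschitz solution on any time interval.
\end{abstract}

\tableofcontents

\section{Introduction}

The purpose of this paper is to determine how many derivatives the initial data need in order that the free boundary problem of ideal compressible magnetohydrodynamics (MHD) have a classical solution. In a moving domain $\varOmega(t)\subset\mathbb R^d$, $d=2,3$, the density $\rho$, velocity $v$, magnetic field $H$, and entropy $S$ satisfy
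\begin{equation}\label{MHD}
\begin{gathered}
D_t\rho+\rho\nabla\cdot v=0,\qquad \rho D_tv-H\cdot\nabla H+\nabla q=0,\\
D_tH-H\cdot\nabla v+H\nabla\cdot v=0,\qquad D_tS=0,\qquad \nabla\cdot H=0,
\end{gathered}
\end{equation}
where $D_t=\p_t+v\cdot\nabla$ and $q=p+\frac12|H|^2$ is the total pressure. The equation of state $\rho=\rho(p,S)$ is smooth, and the sound speed $c=(\p_p\rho)^{-1/2}$ is positive in a range $0<\rho_*<\rho<\rho^*$. The boundary $\varSigma(t)$, with exterior normal $n$, moves with the fluid, and
\begin{equation}\label{BC}
q=0,\qquad H\cdot n=0\qquad\text{on }\varSigma(t).
\end{equation}
At the initial time we assume the Rayleigh--Taylor sign condition $\nabla_nq<0$.

{\sc Trakhinin--Wang} \cite{TW} were the first to solve this problem. Their Nash--Moser scheme takes data in $H^{m+3/2}$, $m\ge20$, to a solution in the anisotropic space $H_*^{m-9}$ of {\sc Chen} \cite{Chen}. Some anisotropy is expected, in view of the linear ill-posedness result of {\sc Ohno--Shirota} \cite{OS}. For isentropic flows in three dimensions, {\sc Lindblad--Zhang} \cite{LZ} then obtained smooth solutions, {\it a priori} estimates without loss in $H_*^m$ for $m\ge8$, and continuous dependence in $H_*^{m-2}$. They deduced existence for $H^m$ data, $m\ge 8$, under the hypothesis that the data are limits of smooth data compatible to all orders. To our knowledge this is the best earlier result for \eqref{MHD}--\eqref{BC}. See \cite{TW2,Zhang} for problems with surface tension.

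More is known for two related models. Incompressible free boundary MHD is well-posed for $s>d/2+1$ by {\sc Ifrim et al.}~\cite{IPTT2}; see also {\sc Hao--Yang} \cite{HY}. For a three-dimensional compressible liquid without magnetic field, {\sc Luo--Zhang} \cite{LuoZ} have recently proved well-posedness for $s>3$, with half a derivative more on the enthalpy and on $\nabla\cdot v$.

We show that the threshold for \eqref{MHD}--\eqref{BC} is
\[
s_*:=\frac{d+3}{2}.
\]
The problem is well-posed for $s>s_*$ (Theorem \ref{thm1}), whereas for $s<s_*$ there may be no Lipschitz solution (Theorem \ref{thm2}). In particular the usual exponent $d/2+1$ is not the right one here. The heuristic reason is the cusp resonance of slow waves (see \cite{GKP}): a boundary trace of tangential frequency $\la$ creates a layer of thickness $\la^{-3/2}$, so the trace has to be $C^{3/2}$ along the field lines.

We construct the solution as a limit of smooth solutions with regularized data. This uses an $L^2$ bound for differences, a high-order energy estimate, and frequency envelopes, as in {\sc Ifrim--Tataru} \cite{IT} and \cite{IPTT1,IPTT2}. Our $L^2$ bound is modeled on the one in \cite{IPTT1}. The high-order estimate uses square root weights, familiar from the physical vacuum problem \cite{JM}, and the good unknown of {\sc Alinhac} \cite{Al} with further corrections, an idea that also appears in \cite{LZ}.

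In these estimates a normal derivative costs two tangential ones, which would lead to $s>s_*+1$. The main work is to save that derivative. We do so by a reflection argument for the derivatives along the flow and the field lines, a Rellich identity in the spirit of \cite{LLT}, and an estimate of order $3/2$ in the normal direction.

The paper is arranged as follows. Section \ref{sec2} contains the formulation in a fixed domain and the main theorems. Section \ref{sec3} gives the energy estimates and Section \ref{sec4} the Lipschitz estimates. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec5} and \ref{sec6}.

\section{Nonlinear Problem and Main Theorems}\label{sec2}

As in \cite{TW}, let $\varOmega(t)=\{x_1>\vp(t,x'),\ x'\in\mathbb T^{d-1}\}$ and $U=(q,v,H,S)$. Let $\mathcal U$ be the open set of states with $\rho_*<\rho<\rho^*$. Functions of $U$ are extended smoothly from the compact subset of $\mathcal U$ under consideration to all of $\mathbb R^{2d+2}$. We fix a constant state $\bar U\in\mathcal U$ and write $X=(U,\vp)$, $\bar X=(\bar U,0)$.

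We replace $U$ by $U(t,x_1+\vp(t,x'),x')$, which is defined in $\varOmega=\{x_1>0\}$, with boundary $\varSigma=\{x_1=0\}$. Write $\p_0=\p_t$. The symbol $\p$ stands for any $\p_i$, and $\bp$ for any $\p_i$ with $i\ne1$. Put
\begin{gather*}
\bar\nabla=(0,\nabla'),\quad N=(1,-\nabla'\vp),\quad \p_i^\vp=\p_i-\p_i\vp\,\p_1,\quad \nabla^\vp=N\p_1+\bar\nabla,\\
\tau=1/\rho,\quad b=\tau H,\quad \vartheta=\nabla^\vp\cdot v,\quad \varkappa=\rho c^2+|H|^2,\quad a=\p_1q|_\varSigma .
\end{gather*}
The derivatives along the flow and along the field lines are
\begin{alignat*}{2}
Z_0&=\p_t^\vp+v\cdot\nabla^\vp=\p_t+v'\cdot\nabla'+\zeta_0\p_1,&\qquad \zeta_0&=v\cdot N-\p_t\vp,\\
Z_1&=b\cdot\nabla^\vp=b'\cdot\nabla'+\zeta_1\p_1,&\zeta_1&=b\cdot N.
\end{alignat*}
We write $(Z,\xi,\zeta)$ for either $(Z_0,v,\zeta_0)$ or $(Z_1,b,\zeta_1)$. For $V=(V_q,V_v,V_H,V_S)$ let
\begin{gather*}
\cL V=A_0Z_0V+A_1Z_1V+(\nabla^\vp\cdot V_v,\nabla^\vp V_q,0,0),\\
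A_0V=\Big(\frac{V_q-H\cdot V_H}{\rho c^2},\ \rho V_v,\ V_H-\frac{V_q-H\cdot V_H}{\rho c^2}H,\ V_S\Big),\qquad A_1V=-\rho\,(0,V_H,V_v,0).
\end{gather*}
Thus $\cL=\sum_{i=0}^dB_i(U)\p_i^\vp=\sum_{i\ne1}B_i\p_i+B_N\p_1$ with symmetric matrices, $B_0=A_0>0$, and
\begin{equation}\label{BN}
B_NV=(\zeta_0A_0+\zeta_1A_1)V+(N\cdot V_v,NV_q,0,0).
\end{equation}
Problem \eqref{MHD}--\eqref{BC} becomes
\begin{equation}\label{NP}
\cL U=0,\ \ \nabla^\vp\cdot H=0\ \text{ in }\varOmega,\qquad q=\zeta_0=\zeta_1=0\ \text{ on }\varSigma,\qquad X|_{t=0}=X^{\rm in}.
\end{equation}

For pairs, $H^s$ means $H^s(\varOmega)\times H^s(\varSigma)$. If $X^{\rm in}-\bar X\in H^s$ and $s>d/2+1$, then $\cL U=0$ and $\zeta_0|_\varSigma=0$ determine the formal derivatives $\p_t^jX|_{t=0}\in H^{s-j}$ for $1\le j\le s$.

\begin{definition}
We call $X^{\rm in}\in\bar X+H^s$ an \emph{admissible $H^s$ datum} if $U^{\rm in}$ takes values in a compact subset of $\mathcal U$, if $\nabla^\vp\cdot H=0$, $\zeta_1|_\varSigma=0$ and $a>0$, and if $\p_t^jq|_{t=0}$ vanishes on $\varSigma$ for $0\le j<s-\frac12$. A datum is \emph{smooth} if it is admissible for every $s$.

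A \emph{Lipschitz solution} is a Lipschitz pair $X$ satisfying \eqref{NP} almost everywhere, such that $U-\bar U\in L^\infty(0,T;L^2)$ and $U$ takes values in a compact subset of $\mathcal U$. It is \emph{smooth} if $X-\bar X\in C^\infty([0,T];H^k)$ for all $k$.
\end{definition}

Let $\sigma(x_1)$ be smooth and nondecreasing, equal to $x_1$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Set
\[
\D^\alpha=\sigma^{\alpha_1/2}\p^\alpha,\qquad \alpha=(\alpha_0,\dots,\alpha_d).
\]
For $j\in\mathbb N$, let $\cH^j$ consist of the functions $f(x)$ with $\D^\alpha f\in L^2(\varOmega)$ for $|\alpha|\le j$, $\alpha_0=0$. Between consecutive integers define $\cH^s$ by Hilbert space interpolation. Lemma \ref{weights} below gives $H^j\subset\cH^j\subset H_*^j$.

\begin{theorem}[Well-posedness]\label{thm1}
Let $s>s_*$ with $s-\frac12\notin\mathbb N$, let $M,\kappa_0>0$, and let $\mathcal K\subset\mathcal U$ be compact. There is $T>0$ such that the following holds for all admissible $H^s$ data with $\|X^{\rm in}-\bar X\|_{H^s}\le M$, values in $\mathcal K$, and $a\ge\kappa_0$.
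\begin{itemize}
\item[\rm(a)] Problem \eqref{NP} has a solution on $[0,T]$ with $U\in C^1$, $\vp\in C^2$, and
\[
\p_t^j(X-\bar X)\in C\big([0,T];\cH^{s-j}\times H^{s-j}(\varSigma)\big)\qquad\text{for }0\le j<s.
\]
The corresponding norms are bounded in terms of $s,M,\kappa_0,\mathcal K$.
\item[\rm(b)] It is the only Lipschitz solution with these data.
\item[\rm(c)] The map $X^{\rm in}\mapsto X-\bar X$ is continuous from the $H^s$ topology to $C([0,T];\cH^s\times H^s(\varSigma))$.
\end{itemize}
\end{theorem}

\begin{theorem}[Nonexistence]\label{thm2}
Suppose that $\mathcal U$ contains a state with $q=0$. Then, for a suitable $\bar U$, there is a datum that is an admissible $H^s$ datum for every $s\in(d/2+1,s_*)$ and for which \eqref{NP} has no Lipschitz solution on any interval $[0,T]$, $T>0$.
\end{theorem}

\begin{remark}\rm
The hypothesis of Theorem \ref{thm2} is necessary for admissible data to exist at all. If $s>s_*$ is a half-integer, Theorem \ref{thm1} applies with any slightly smaller exponent, so a unique classical solution exists for every $s>s_*$. For example, $H^3$ data suffice for $d=2$ and $H^4$ data for $d=3$.
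\end{remark}

\begin{remark}\rm
We do not settle the endpoint $s=s_*$, and we do not treat the relativistic system of \cite{TW}. Theorem \ref{thm2} says nothing about solutions that are not Lipschitz.
\end{remark}

We record the identities that will be used. The equations read
\begin{equation}\label{lag}
Z_0\tau=\tau\vartheta,\qquad Z_0v=Z_1H-\tau\nabla^\vp q,\qquad Z_0b=Z_1v,\qquad Z_0S=0.
\end{equation}
Hence $[Z_0,Z_1]=0$. Also $[\p_i^\vp,Z]=\p_i^\vp\xi\cdot\nabla^\vp$ and
\begin{equation}\label{nc}
\p_1q=\rho(Z_1H_1-Z_0v_1),\qquad \p_1\zeta=N\cdot\p_1\xi=\rho Z\tau-\nabla'\cdot\xi',\qquad N\cdot\p_1H=-\nabla'\cdot H'.
\end{equation}
The divergence of the momentum equation is
\begin{gather}
\Delta^\vp q+\rho Z_0\vartheta=\cQ:=\rho\big(\p_i^\vp b_j\p_j^\vp H_i-\p_i^\vp v_j\p_j^\vp v_i-\nabla^\vp\tau\cdot\nabla^\vp q\big),\label{ell}\\
\text{where}\quad\Delta^\vp=|N|^2\p_1^2-2\nabla'\vp\cdot\nabla'\p_1+\Delta'-\Delta'\vp\,\p_1.\notag
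\end{gather}
Finally, $Z_0p=-\rho c^2\vartheta$ and $H\cdot Z_0v=-Z_1p$ give
\begin{equation}\label{cusp}
Z_0q=-\varkappa\vartheta+\rho H\cdot Z_1v,\qquad Z_0^2q=-\varkappa Z_0\vartheta-\rho Z_1^2p+\mathcal W.
\end{equation}
Here and below $\mathcal W$ is a quadratic form in $(Z_0U,Z_1U)$ with coefficients smooth in $U$.

\section{Energy Estimates}\label{sec3}

Throughout, $T\le1$ and $L^pL^r$ means $L^p_{x'}L^r_{x_1}$. We put $\|f\|_j=\sum_{|\alpha|\le j}\|\D^\alpha f(t)\|_{L^2(\varOmega)}$, time derivatives included. For a pair, we add the $L^2(\varSigma)$ norms of the derivatives of order at most $j$ of its second component.

\subsection{Properties of the Weighted Spaces}

\begin{lemma}\label{weights}
For smooth functions of $x_1$ let $|f|_j=\sum_{k\le j}\|\sigma^{k/2}f^{(k)}\|_{L^2(\mathbb R_+)}$. Then
\[
|f'|_j\ls|f|_{j+2},\qquad \Big|\int\sigma^{j+1}f^{(j+1)}g^{(j+1)}\Big|\ls|f|_{j+2}|g|_j,\qquad \|\sigma^{j/2}f^{(j)}\|_{L^\infty}^2\ls|f|_j|f|_{j+2}.
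\]
Moreover, let $\la\ge1$ and let $f(t,x)$ satisfy $\|f\|_j\le B\la^j$ at $t=0$ for all $j\le m$, and on $[0,T]$ for $j=0$ and $j=m$. Then $\|f\|_j\ls B\la^j$ on $[0,T]$ for all $j\le m$, uniformly in $T$. The same is true for pairs.
\end{lemma}

\begin{proof}
The first inequality follows from Hardy's inequality $\int\sigma^kg^2\ls\int\sigma^{k+2}(g^2+g'^2)$. The second follows from the first after one integration by parts. The third follows from both by integrating $(\sigma^j|f^{(j)}|^2)'$.

For the last assertion put $n_j=\sup_t\|f\|_j+B\la^j$. For spatial derivatives we integrate by parts. For pure time derivatives we use $\sup\|g'\|\le\|g'(0)\|+C(\sup\|g\|\sup\|g''\|)^{1/2}$. This gives $n_j^2\ls n_{j-1}n_{j+1}$, hence $n_j\ls n_0^{1-j/m}n_m^{j/m}$.
\end{proof}

\subsection{Stability in $L^2$}

\begin{proposition}\label{stab}
Let $X$ and $X^\flat$ be Lipschitz solutions. Suppose that $X$ satisfies $a\ge1/K$ and
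\begin{equation}\label{strong}
\|\vp\|_{W^{2,\infty}}+\sup_t\|(\p_1U,\p\p_1q,\bp\p_1\zeta_0)\|_{L^\infty L^2}+\|Z_0a\|_{L^1(0,T;L^\infty)}\le K.
\end{equation}
There is $C$, depending only on $K$ and on the Lipschitz norms and ranges of the two solutions, such that for every Lipschitz weight $\varpi(t,x')\ge0$ with $\p_t\varpi+C|\nabla'\varpi|\le0$,
\[
\|\varpi^{1/2}(X^\flat-X)(t)\|_0\le C\|\varpi^{1/2}(X^\flat-X)(0)\|_0 .
\]
\end{proposition}

\begin{proof}
Let $\psi=\vp^\flat-\vp$. Extend $U$ to $x_1<0$ so that $q,\zeta_0$ are odd and $v',H,S$ are even. The extension is Lipschitz, and $\p_1q$, $\p_1\zeta_0$ are even. By \eqref{strong},
\[
|\bp q|+|\bp\zeta_0|\ls|x_1|^{1/2},\qquad |q-ax_1|\ls|x_1|^{3/2}.
\]
Comparing $\cL U$ at $x_1$ and at $-x_1$, we get $|\cL U|\ls|x_1|^{1/2}$ for $x_1<0$. On $\{x_1>\psi\}$ the function $u=U^\flat(t,x_1-\psi,x')-U$ therefore satisfies
\[
\textstyle\sum_iB_i(U^\flat)\p_i^\vp u=O\big(|u|+|x_1|^{1/2}\mathbf 1_{x_1<0}\big).
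\]
The last term has $L^2_{x_1}$ norm $O(|\psi|)$. By \eqref{BN}, the boundary term in the energy identity for $u$ is the integral of $2\varpi u_qN^\flat\cdot u_v$ over $x_1=\psi$. There
\[
u_q=-a\psi+O(|\psi|^{3/2}),\qquad N^\flat\cdot u_v=Z_0|_\varSigma\,\psi+O(|\psi|),
\]
so $2u_qN^\flat\cdot u_v=-aZ_0(\psi^2)+O(|\psi|^{3/2}|u|)$. Since $u$ is Lipschitz,
\[
|\psi|^{3/2}|u|\le|\psi|^{9/4}+|u|^3\ls\psi^2+\int_\psi^\infty|u|^2\,dx_1.
\]
The terms containing derivatives of $\varpi$ have a good sign if $C$ is large. Thus
\[
\mathcal E=\int\varpi\,u\cdot A_0(U^\flat)u+\int_\varSigma\varpi a\psi^2
\]
satisfies $\mathcal E'\ls(1+\|Z_0a\|_{L^\infty})\mathcal E$. Finally $\|U(\cdot+\psi)-U\|_{L^2_{x_1}}\ls|\psi|$, so $\mathcal E$ is comparable to $\|\varpi^{1/2}(X^\flat-X)\|_0^2$.
\end{proof}

\subsection{Higher-order Energy Estimates}

\begin{proposition}\label{high}
Let $r>s_*$ with $2r\notin\mathbb N$, let $0<\eta\le\min\{1,r-s_*\}$, let $m\ge2r+12$ be an integer, and let $\la=2^n$. Let $X=\bar X+\sum_{l=0}^nY_l$ be a smooth solution with values in a fixed compact subset of $\mathcal U$. Assume that on $[0,T]$
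\begin{gather}
\|Y_l\|_j\le K2^{l(j-r)}\qquad(j\le m-1),\label{H1}\\
a\ge1/K,\quad|\p_1U|\le K,\quad|\D^\gamma\p_1U|\le K\la^{1-\eta}\ \ (|\gamma|=1),\quad\|Z_0a\|_{L^1(0,T;L^\infty)}\le K.\label{H2}
\end{gather}
Then, with constants independent of $n$ and $T$, $X$ is Lipschitz, satisfies a bound \eqref{strong}, and
\[
\|X(t)-\bar X\|_m\ls\|X(0)-\bar X\|_m+\la^{m-r-\eta}.
\]
\end{proposition}

\begin{proof}
{\it Step 1: product rules.} Put $i\star j=\max\{i,j,i+j-2\}$ and
\[
\ell_k=\la^{(k-r)_+}\ \ (k<m),\qquad\ell_m=\|X(t)-\bar X\|_m+\la^{m-r-\eta},\qquad\sm_k=\la^{(k-2+s_*-r)_+}.
\]
If $i\le j$ and $i\star j\le m$, then $\sm_i\sm_j\le\sm_{i\star j}$ and $\sm_i\ell_j\le\ell_{i\star j}$. To check the latter we may assume $\sm_i>1$, so that $i\ge3$. If $j>r$, use $\sm_i\le\la^{i-2-\eta}$. If $j<r$, use $s_*\le3\le j$. Define classes of functions by
\begin{align*}
f\in\cF_k^\infty:&\quad\|f\|_{L^2L^\infty}\ls\ell_k,\text{ and if }k\le m-4\text{ also }\|f\|_{L^\infty}\ls\sm_k;\\
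f\in\cF_k:&\quad\|f\|_{L^2}\ls\ell_k,\text{ and if }k\le m-5\text{ also }\|f\|_{L^\infty L^2}\ls\sm_k,\ f\in\cF^\infty_{k+1};
\end{align*}
and let $\cG_k=\cF_k^\infty+\cF_{k-1}$. Placing the factor with the smaller index in $L^\infty_{x'}$, we obtain
\begin{equation}\label{star}
\cG_i\cF_j\subset\cF_{i\star j}\qquad\text{if }i\star j\le m.
\end{equation}
Apply Lemma \ref{weights} and the Gagliardo--Nirenberg inequality on $\mathbb T^{d-1}$ to each $Y_l$, and sum over $l$. Together with \eqref{star} this gives, for smooth $F$ and indices up to $m$,
\[
\D^\alpha(F(U)-F(\bar U))\in\cF_{|\alpha|},\qquad\D^\alpha\p_1U\in\cF_{|\alpha|+2},\qquad\p^\alpha\vp\in\cF^\infty_{|\alpha|}.
\]
In particular $\p U$ and $\bp^2\vp$ are bounded. By the Leibniz rule, for $1\le|\gamma|\le m$,
\begin{equation}\label{kin}
\p^\gamma\zeta+Z\p^\gamma\vp=\sum_{\beta<\gamma}\binom\gamma\beta\p^\beta N\cdot\p^{\gamma-\beta}\xi\in\sigma^{-\gamma_1/2}\cF_{|\gamma|}.
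\end{equation}
Hence $\D^\gamma\zeta\in\cG_{|\gamma|+1}$ for $|\gamma|<m$.

\smallskip
{\it Step 2: noncharacteristic variables.} We claim that for $|\alpha|\le m-1$
\begin{equation}\label{ncF}
\D^\alpha(ZU,\p_1q,\p_1\zeta)\in\cF_{|\alpha|+1},\qquad\sigma^{-1/2}\D^\alpha\zeta\in\cG_{|\alpha|+1}.
\end{equation}
Use induction on $|\alpha|$. The function $\D^\alpha(\zeta\p_1U)$ is a combination of $\D^\alpha\zeta\,\p_1U$ and of $\sigma^{-1/2}\D^\beta\zeta\,\D^{\alpha-\beta+e_1}U$ with $\beta<\alpha$. By \eqref{star}, and by $|\p_1U|\le K$ when $\alpha=0$, it lies in $\cF_{|\alpha|+1}$. This settles $ZU$, and \eqref{nc} settles $\p_1q$ and $\p_1\zeta$. If $\alpha_1\ge1$, then $\sigma^{-1/2}\D^\alpha\zeta=\D^{\alpha-e_1}\p_1\zeta\in\cF_{|\alpha|}$. If $\alpha_1=0$, we use $|\p^\alpha\zeta|\le x_1^{1/2}\|\p^\alpha\p_1\zeta\|_{L^2_{x_1}}$ for $x_1\le1$, and $\D^\alpha\zeta\in\cG_{|\alpha|+1}$ for $x_1\ge1$. This proves \eqref{ncF}.

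Solving \eqref{ell} for $\p_1^2q$, and applying Lemma \ref{weights} to $\p_1\zeta_0$, we also get
\begin{equation}\label{low}
\|\p_1^2q\|_{L^\infty L^2}\ls1,\qquad\|(\D^\gamma\p_1^2q,\p_1^2\zeta_0)\|_{L^\infty L^2}\ls\sm_3\quad(|\gamma|=1).
\end{equation}
Now \eqref{strong} follows.

\smallskip
{\it Step 3: the good unknown.} Fix $|\alpha|=m$ and let $k=\alpha_1$. Write $f\equiv g$ if $\|\sigma^{k/2}(f-g)\|_{L^2}\ls\ell_m$. Let $\mathbf e_q,\mathbf e_v$ be the unit vectors of the components $q$ and $v_1$. Apply $\p^\alpha$ to $\cL U=0$. For $0<\beta<\alpha$ the products
\[
\D^\beta A_\nu\,\D^{\alpha-\beta}ZU,\quad\D^\beta\xi\,\D^{\alpha-\beta}\nabla'U,\quad\sigma^{-1/2}\D^\beta\zeta\,\D^{\alpha-\beta+e_1}U,\quad\p^\beta N\,\D^{\alpha-\beta}\p_1q
\]
lie in $\cG_{|\beta|+1}\cF_{m+1-|\beta|}\subset\cF_m$. For $\beta=\alpha$ the first two are $O(\ell_m)$ in $L^2$ because $\p U$ is bounded. By \eqref{kin}, the terms containing $\p^\alpha\zeta$ and $\p^\alpha N$ cancel against $\cL(\p^\alpha\vp\,\p_1U)$. Since $|\cL\p_1U|\ls|\p_1U|$, we are left with
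\begin{equation}\label{g1}
\cL(\p^\alpha U-\p^\alpha\vp\,\p_1U)\equiv-\sum_{0<\beta<\alpha}\binom\alpha\beta(\p^\beta N\cdot\p^{\alpha-\beta}\p_1v)\,\mathbf e_q.
\end{equation}
The right side is too large and has to be removed. Put $\phi_i=\alpha_i\p^{\alpha-e_i}\vp$. If $\phi_i\neq0$, then $k=0$ or $k=i=1$, so that $\sigma^{k/2}\p_i=\D^{e_i}$. We claim that, for each $i$,
\begin{equation}\label{g2}
\cL(\phi_i\p_i\p_1U)\equiv(\bar\nabla\phi_i\cdot\p_i\p_1v-\phi_i\p_iN\cdot\p_1^2v)\,\mathbf e_q,\qquad\cL(\phi_i\p_i\p_1q\,\mathbf e_q)\equiv0.
\end{equation}
By \eqref{kin}, $Z\phi_i\in-\alpha_i\p^{\alpha-e_i}\zeta+\cF_{m-1}$. Multiplied by $\D^{e_i}\p_1U$, the first part lies in $\cG_m\cF_2$, and the second has norm $\ls\ell_{m-1}\la^{1-\eta}\le\ell_m$ by \eqref{H2}. Also $\bp\phi_i\,\D^{e_i}\p_1q\in\cG_m\cF_2$. Next,
\[
\sigma^{k/2}|\cL\p_i\p_1U+\p_iB_N\,\p_1^2U|\ls\sum_{|\gamma|\le1}|\D^\gamma\p U|,\qquad|\D^{e_i}(\zeta_\nu A_\nu)|\ls\sigma^{1/2}.
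\]
By \eqref{BN} and \eqref{low}, the function $\sigma^{k/2}(\cL\p_i\p_1U+\p_iN\cdot\p_1^2v\,\mathbf e_q)$ thus has $L^\infty L^2$ norm $\ls\sm_3$. As $\ell_{m-1}\sm_3\le\ell_m$, the first relation in \eqref{g2} follows. The second follows from \eqref{ncF}--\eqref{low}.

Define
\begin{align*}
G&=\sum_{1\le|\beta|\le m-2}\binom\alpha\beta\p^\beta N\cdot\p^{\alpha-\beta}v-\sum_i\phi_i\,\p_iN\cdot\p_1v,\\
V&=\p^\alpha U-\p^\alpha\vp\,\p_1U-\sum_i\phi_i\,\p_i\p_1(U-q\mathbf e_q)+G\mathbf e_v .
\end{align*}
By \eqref{star}, $ZG\equiv0$. So $\cL(G\mathbf e_v)\equiv\p_1G\,\mathbf e_q$, and \eqref{g1}--\eqref{g2} give $\cL V\equiv0$. Moreover, $\sigma^{k/2}V$ differs from $\D^\alpha U-\p^\alpha\vp\,\p_1U$ by $O(\la^{m-r-\eta})$ in $L^2$. By \eqref{kin},
\begin{equation}\label{Vnc}
\begin{aligned}
V_q&=\p^\alpha q-\p^\alpha\vp\,\p_1q,\\
N\cdot V_v&=\p^\alpha\zeta_0+Z_0\p^\alpha\vp-\p^\alpha\vp\,\p_1\zeta_0+\textstyle\sum_i(\bar\nabla\phi_i\cdot\p_iv-\phi_i\p_i\p_1\zeta_0).
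\end{aligned}
\end{equation}

\smallskip
{\it Step 4: the energy identity.} If $k=0$, then on $\varSigma$ we have $V_q=-a\p^\alpha\vp$ and $\|N\cdot V_v-Z_0\p^\alpha\vp\|_{L^2(\varSigma)}\ls\ell_m$. Therefore
\[
\frac d{dt}\Big(\int_\varOmega V\cdot A_0V+\int_\varSigma a|\p^\alpha\vp|^2\Big)\ls(1+\|Z_0a\|_{L^\infty})\ell_m^2.
\]
If $k\ge1$, there is no boundary term, and \eqref{BN} gives
\[
\frac d{dt}\int_\varOmega\sigma^kV\cdot A_0V\ls\ell_m^2+\int_\varOmega\sigma^{k-1}|V_q||N\cdot V_v|\ls\ell_m^2.
\]
The last step uses \eqref{Vnc}, where now $\p^\alpha\vp=0$, together with \eqref{ncF}--\eqref{low}. We sum over $\alpha$ and apply Gr\"onwall's inequality.
\end{proof}

\subsection{Smooth Solutions}

\begin{proposition}\label{smooth}
A smooth datum generates a smooth solution on some interval $[0,T]$. The solution can be continued as long as $\|X-\bar X\|_{18}$ and $1/a$ stay bounded and $U$ stays in a compact subset of $\mathcal U$.
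\end{proposition}

A version for isentropic flows is in \cite{LZ}. We derive the present one from \cite{TW}.

\begin{proof}
The second assertion follows from the first and from Proposition \ref{high} with $n=0$, $r=13/4$ and $m=19,20,\dots$.

For the first assertion we use the coordinates of \cite{TW}, which agree with ours near $\varSigma$. Let $\|\cdot\|_{k,*}$ be the norm of $H^k_*((0,T)\times\varOmega)\times H^k((0,T)\times\varSigma)$. In $H_*^k$, the derivatives $\bp$ and $\sigma\p_1$ count once and $\p_1$ counts twice. Besides the product, trace and smoothing estimates for these spaces \cite[\S3.2 and Proposition 4.3]{TW}, we need two results.

(i) \cite[Theorem 2.1]{TW}. For smooth data and each large $m$, there is a unique solution of class $\bar X+H^m$ on some interval $[0,T_m]$.

(ii) \cite[Theorem 3.1]{TW}. Let $\mathring X$ be a smooth pair with values in $\mathcal U$, with $\zeta_0=\zeta_1=0$ and $a\ge\kappa_0/2>0$ on $\varSigma$, and with $\|\mathring X-\bar X\|_{10,*}\le K_0$. Linearize $\cL U$ and $(q,\zeta_0)|_\varSigma$ at $\mathring X$, pass to the good unknown $\dot V$, and omit the term proportional to $\psi\,\p_1(\cL\mathring U)$, where $\psi$ is the variation of $\vp$. For $T\le T_0$ and sources $(f,g)$ vanishing in the past, the resulting problem has a unique solution vanishing in the past, and for $k\ge6$
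\[
\|(\dot V,\psi)\|_{k,*}\ls\|(f,g)\|_{k+1,*}+\|\mathring X-\bar X\|_{k+4,*}\|(f,g)\|_{7,*}.
\]
The time $T_0$ is fixed in \cite[\S3.5]{TW} by the case $k=6$, so it does not depend on $k$.

Let $X$ be given by (i) for one large $m$, and let $T$ be small. It suffices to show that $\|X-\bar X\|_{m,*}<\infty$ implies $\|X-\bar X\|_{m+1,*}<\infty$ on the same interval. Below, $C_0$ denotes absolute constants.

By (i) and Borel's lemma there is a smooth pair $X^a$ with the same Taylor series at $t=0$ as $X$. Let $\mathcal S_\theta$ be the smoothing operators, which preserve vanishing in the past. Starting from $X^a+\mathcal S_\theta(X-X^a)$, subtract from $v_1$ and $H_1$ the traces of $\zeta_0$ and $H\cdot N$, multiplied by a cut-off in $x_1$. Call the result $X_\theta$. This correction leaves $X$ unchanged. Hence $\|X_\theta-X\|_{12,*}\ls\theta^{C_0-m}$, and $\|X_\theta-\bar X\|_{k,*}\ls\theta^{k+C_0}$ for any fixed $k$. For large $\theta$, the pair $X_\theta$ is allowed in (ii), and its residual vanishes to infinite order at $t=0$.

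Let $X_\theta'$ be the result of one Newton step from $X_\theta$, performed with the problem in (ii). Then $\|X_\theta'-\bar X\|_{k,*}\ls\theta^{k+C_0}$. The good unknown of $X-X_\theta'$ solves the same linear problem. Its sources are the Taylor remainder and the omitted term, and both are quadratic in $X-X_\theta$. So $\|X-X_\theta'\|_{6,*}\ls\theta^{C_0-2m}$. Interpolation with $k$ large gives $\|X'_{2\theta}-X'_\theta\|_{m+1,*}\ls\theta^{C_0-m}$. This is summable over dyadic $\theta$ when $m>C_0$.
\end{proof}

\section{Lipschitz Estimates}\label{sec4}

\subsection{Main Result of the Section}

Let $E^\theta=H^\theta(\mathbb R_+)\oplus\mathbb R$, the second summand being the constants. Write $\|\cdot\|_{(\theta)}$ and $[\,\cdot\,]_\theta$ for the norms of $L^2_{x'}E^\theta$ and $L^\infty_{x'}E^\theta$. In this way functions of $(t,x')$ are included. Likewise, in $\|f\|_j$ the limit of $f$ as $x_1\to\infty$ is now measured separately, as a function on $\varSigma$.

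Let $X_0,\dots,X_{n_*}$ be smooth solutions on $[0,T]$ with values in a fixed compact subset of $\mathcal U$. An expression $F$ in $X$ and its derivatives defines a sequence $F_n$. We set $\delta F_n=F_n-F_{n-1}$, $\delta F_0=F_0$, and $\la=2^n$, and we usually omit $n$. Constants never depend on $n$, $n_*$ or $T$.

\begin{proposition}\label{lip}
Let $0<\eta\le\frac14$ and $r=s_*+2\eta$. Assume that for all $j,l$
\begin{equation}\label{Lhyp}
\|\delta X\|_j\ls\la^{j-r},\qquad\|\p_t^j\delta(X-\bar X)(0)\|_{H^l}\ls\la^{j+l-r},\qquad\|\p_1\delta U\|_{(1/2)}\ls\la^{2+\eta-r}.
\end{equation}
Then for every $\ve>0$ and $|\gamma|\le1$,
\[
\|\p_1\delta U\|_{(1/2)}\ls\la^{2-r+\ve},\qquad\la^{-|\gamma|}\|\D^\gamma\p\,\delta U\|_{L^\infty}+\|\delta(Z_0a)\|_{L^2(0,T;L^\infty)}\ls\la^{-2\eta+\ve}.
\]
\end{proposition}

The proof occupies the rest of the section. All bounds below are trivial for $n=0$.

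\subsection{A Calculus for Differences}

Call a sequence $f_n$ \emph{temperate} if there is $C$ such that $\|f_n\|_j\ls_j\la^{j+C}$ for all $j$. By Lemma \ref{weights}, derivatives and products of temperate sequences are temperate. We write $f=O_\theta(k)$ if $f$ is temperate and
\begin{equation}\label{O}
\sup_t\|\p_t^jf_n\|_{(\theta)}\ls\la^{j+k-r+\ve}\qquad\text{for all }j\ge0,\ \ve>0.
\end{equation}
We write $F\in\cC_\theta(k)$ if $\delta F=O_\theta(k)$, and abbreviate
\[
\cA_k=\cC_0(k),\qquad\cB_k=\cC_{1/2}(k),\qquad\omega=\omega_n=(\sigma+\la^{-2})^{1/2}.
\]

\begin{lemma}\label{free}
{\rm(a)} A temperate sequence is $O_\theta(k)$ as soon as \eqref{O} holds for $j=0$, and at $t=0$ for all $j$.

{\rm(b)} Let $f=O_\theta(k)$ with $0\le\theta\le1$. Then $\bp f$ and $\omega\p_1f$ are $O_\theta(k+1)$, and $f=O_{\theta'}(k+2\theta'-2\theta)$ for $\theta'\ge\theta$. Moreover $[\p_t^jf]_\theta\ls\la^{j+k-2-2\eta+\ve}$.
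\end{lemma}

\begin{proof}
Let $Y$ be $\omega\p_1$ or $\p_i$, $i\ge2$. Since $|\omega'|\ls\la$, composition with the forward flow of $Y$ is uniformly bounded on $E^0$ and $E^1$, hence on $E^\theta$, for times up to $1/\la$. Taylor's formula along the flow gives, for $\varLambda=\la^{1+\ve}$ and $j<l$,
\[
\|Y^jf\|_{(\theta)}\ls\varLambda^j\|f\|_{(\theta)}+\varLambda^{j-l}\|Y^lf\|_{(\theta)}.
\]
Lemma \ref{weights} gives $\|Y^lf\|_{(\theta)}\ls\la^{l+C}$, so the last term is negligible for large $l$. For $Y=\p_t$ we use the same inequality on $[t-1/\varLambda,t]$, or Taylor's formula at $0$ if $t<1/\varLambda$. This proves (a) and the first claim of (b). The second follows by interpolation with $\|f\|_{(l)}\ls\la^{2l+C}$. The third follows from the Gagliardo--Nirenberg inequality in $x'$, since $r-\frac{d-1}2=2+2\eta$.
\end{proof}

Let $0\le\theta\le\theta_1,\theta_2\le\frac12$ and $\theta_1+\theta_2=\theta+\frac12$. We write $F_n=\sum_{l\le n}\delta F_l$ and use $E^{\theta_1+\ve}\cdot E^{\theta_2}\subset E^\theta$. This gives the product rule
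\begin{equation}\label{P}
F\in\cC_{\theta_1}(k),\ \ f=O_{\theta_2}(l)\quad\Longrightarrow\quad Ff=O_\theta\big(l+(k-2-2\eta)_+\big).
\end{equation}
We apply it, often without comment, to $\delta(FG)_n=F_n\,\delta G_n+G_{n-1}\delta F_n$. If $F\in\cB_{2+\eta}$, then $[F_n]_{1/2+\ve}\ls1$ for small $\ve$. Such $F_n$ are therefore multipliers on $E^\theta$, $\theta\le\frac12$, \emph{with no loss of $\la^\ve$}. This is what we use whenever Gr\"onwall's inequality is applied.

By \eqref{Lhyp}, Lemma \ref{free}(a), and interpolation between $E^0$ and $E^{3/2}$,
\[
\vp\in\cB_0,\qquad F(U)\in\cA_0\cap\cB_{3/4},\qquad\p_1U\in\cM:=\cA_{3/2}\cap\cB_{2+\eta}
\]
for smooth $F$. We have $\cA_k\subset\cB_{k+1}$, and $\cA_1\subset\cM$ are algebras. Moreover,
\begin{equation}\label{MA}
(\cM+\cB_2)\,\cA_k\subset\cA_k\qquad\text{for }k=2,3.
\end{equation}
For $\cM\cA_2$ this uses \eqref{P} with $\cM\subset\cC_{1/2-\eta}(2)$ and $\cA_2\subset\cC_\eta(2+2\eta)$. The other cases use it with $\theta_1\in\{0,\frac12\}$.

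\begin{lemma}\label{hardy}
Let $G\in\cC_1(k)$, $k\le2$, vanish on $\varSigma$, and let $\theta\le\frac12$. If $f=O_\theta(l)$ and $F\in\cC_\theta(l)$, then
\[
G\,\p_1f=O_\theta(l+1),\qquad\delta(G\,\p_1F)=G\,\p_1\delta F+O_\theta\big(k+(l-1-2\eta)_+\big).
\]
\end{lemma}

\begin{proof}
If $g(0)=0$, then $|(g/\omega)'|\ls|g'|/\omega+\omega^{-2}\|g\|_{E^1}$. Since $W^{1,1/(1-\ve)}(0,2)\subset H^{1/2+\ve}(0,2)$, we get $\|g/\omega\|_{E^{1/2+\ve}}\ls\la^{2\ve}\|g\|_{E^1}$. The same embedding gives $\|\omega_n/\omega_i\|_{E^{1/2+\ve}}\ls\la^{2\ve}$ for $i\le n$. Now write
\[
G\,\p_1f=\frac G\omega\,\omega\p_1f,\qquad\delta G_n\,\p_1F_{n-1}=\frac{\delta G_n}{\omega_n}\sum_{i<n}\frac{\omega_n}{\omega_i}\,\omega_i\p_1\delta F_i,
\]
and apply Lemma \ref{free}(b).
\end{proof}

Clearly $\zeta\in\cA_1\cap\cC_1(2)$. So $\delta(\zeta\p_1U)=\zeta\p_1\delta U+\delta\zeta\,\p_1U_{n-1}=O_0(1)$, and $ZU\in\cA_1$. By \eqref{nc},
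\[
\p_1q\in\cA_1,\qquad N\cdot\p_1y\in\cA_1\quad\text{for }y\in\{v,b,H\}.
\]
Thus $\zeta\in\cC_1(1)$, and in the situation of Lemma \ref{hardy}
\begin{equation}\label{Z}
Zf=O_\theta(l+1),\qquad\delta(ZF)=Z\delta F+O_\theta(\max\{1,l-2\eta\}).
\end{equation}
In particular
\begin{equation}\label{Wcrude}
ZU\in\cA_1\cap\cB_{7/4},\qquad\p_1ZU=Z\p_1U+\p_1\xi\cdot\nabla^\vp U\in\cB_{3+\eta}.
\end{equation}
Let $\cN=\cA_1\cap\cC_1(2)$. It is an algebra, and $\cN\subset\cB_{3/2}$.

\begin{lemma}\label{null}
Let $y,z\in\{v,b,H\}$.
\begin{itemize}
\item[\rm(a)] $N\cdot\bp y$, $\nabla^\vp q$ and $\bp y\cdot\nabla^\vp q$ belong to $\cN$, and $\p_1y\cdot\nabla^\vp q\in\cA_1$.
\item[\rm(b)] $\p_1^jZq\in\cA_{j+1}$ for $j=0,1,2$.
\item[\rm(c)] $\p_i^\vp y_j\p_j^\vp z_i$ and $\cQ$ have the form $g\cdot\p_1U+g_0$ with $g\in\cN$ and $g_0\in\cA_1$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $\p_1(N\cdot\bp y)=\bp(N\cdot\p_1y)-\bp N\cdot\p_1y\in\cA_2$. Equation \eqref{ell} gives $\p_1^2q\in\cA_2$. For the last two expressions write $\p y\cdot\nabla^\vp q=(N\cdot\p y)\p_1q+\p y'\cdot\nabla'q$, and apply Lemma \ref{hardy} with $G=\nabla'q\in\cC_1(2)$. Its first part gives $\nabla'q\cdot\p_1\delta y'=O_0(1)$, and its second part gives $\nabla'q\cdot\p_1\bp y'\in\cA_2$. The remaining terms are covered by \eqref{P} and \eqref{MA}.

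(b) Use (a) and \eqref{Z} in
\[
\p_1Zq=Z\p_1q+\p_1\xi\cdot\nabla^\vp q,\qquad\p_1^2Zq=Z\p_1^2q+\p_1\xi\cdot\nabla^\vp\p_1q+\p_1(\p_1\xi\cdot\nabla^\vp q).
\]

(c) Use (a), the identity $\nabla^\vp\tau\cdot\nabla^\vp q=\p_1\tau\,N\cdot\nabla^\vp q+\bar\nabla\tau\cdot\nabla^\vp q$, and
\[
\p_i^\vp y_j\p_j^\vp z_i=(N\cdot\p_1y)(N\cdot\p_1z)+\sum_{j\ge2}\big(\p_1y_j\,N\cdot\p_jz+\p_1z_j\,N\cdot\p_jy\big)+\sum_{i,j\ge2}\p_iy_j\p_jz_i.\qedhere
\]
\end{proof}

\subsection{Derivatives along the Flow and the Field Lines}

\begin{lemma}\label{refl}
$Z_0U$ and $Z_1U$ belong to $\cB_{3/2}$.
\end{lemma}

\begin{proof}
The advantage of $W=ZU$ is that $W_q=0$ on $\varSigma$. Since $Z_0$ and $Z_1$ commute,
\begin{equation}\label{Weq}
\cL W=\mathcal W+\big(\p_i^\vp\xi_j\p_j^\vp v_i,\ N(\p_1\xi\cdot\nabla^\vp q)+\bar\nabla\xi_j\,\p_j^\vp q,\ 0,\ 0\big).
\end{equation}
We denote by $\cR$ any term that is both $O_0(1)$ and $O_{1/2}(3/2)$.

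\smallskip
{\it Step 1.} We compare consecutive solutions at the same physical point. Let $\psi=\delta\vp$, fix a large integer $j_*$, and put
\[
\widetilde F_n=\sum_{j=0}^{j_*}\frac{\psi_n^j}{j!}\,\p_1^jF_{n-1},\qquad\dot F=F-\widetilde F .
\]
We have $\psi=O_{1/2}(0)$ and $|\p_t^i\psi|\ls\la^{i-2-\eta}$, while each $\p_1$ costs at most $\la^2$. Hence for $\theta\le\frac12$
\begin{equation}\label{dot}
\p_1F\in\cC_\theta(l)\quad\Longrightarrow\quad\dot F-\delta F=O_\theta\big((l-2-2\eta)_+\big).
\end{equation}
In particular, if $F\in\cC_\theta(k)$ with $k\ge0$, then $\dot F=O_\theta(k)$, and \eqref{P} holds for $\widetilde F$ as well.

The map $F\mapsto\widetilde F$ respects products and smooth functions, and it turns $\p_i^{\vp_{n-1}}$ into $\p_i^{\vp_n}$, up to Taylor remainders in $\psi$ of order at least $j_*$. For instance,
\[
\p_i^{\vp_n}\widetilde F-\widetilde{\p_i^\vp F}=-\p_i\psi\,\psi^{j_*}\p_1^{j_*+1}F_{n-1}/j_*!\,.
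\]
These remainders are $O_{1/2}(C-j_*\eta)$ with $C$ independent of $j_*$. They are of type $\cR$ once $j_*$ is large.

\smallskip
{\it Step 2.} Take the dot of \eqref{Weq}. The left side becomes
\[
\cL\dot W+\sum_\nu\big(\dot A_\nu\widetilde{Z_\nu W}+A_\nu\,\dot\xi^\nu\cdot\nabla^\vp\widetilde W\big)+\cR,\qquad(\xi^0,\xi^1)=(v,b).
\]
Here $\dot U$ is $O_0(0)$ and $O_{1/2}(3/4)$, while $Z_\nu W,\nabla'W\in\cB_{11/4}$. Also
\[
\p_1(N\cdot\dot\xi)=(\p_1\zeta)^{\textstyle\cdot}-\delta N\cdot\p_1\widetilde\xi=O_0(1),
\]
so $N\cdot\dot\xi=O_{1/2}(1/2)$, and $(N\cdot\dot\xi)\p_1\widetilde W=\cR$ by \eqref{Wcrude}. The whole sum is therefore of type $\cR$.

On the right side we use Lemma \ref{null}(a),(c) and the relation $(g\cdot\p_1U+g_0)^{\textstyle\cdot}=\p_1(g\cdot\dot U)+O_0(1)$.

To restore the boundary condition, let $w=\dot W+z\mathbf e_q$ with $z=\delta W_q-\dot W_q$. By \eqref{dot} and Lemma \ref{null}(b), $z=O_0(0)$ and $\p_1z=O_0(1)$. So $\cL(z\mathbf e_q)=(0,N\p_1z,0,0)+\cR$. Writing $w^0,w^1$ for the two choices of $w$, we arrive at
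\begin{equation}\label{weq}
\cL w=C_0w^0+C_1w^1+(\p_1f_0+f_1,\ Nf_2,\ 0,\ 0)+\cR,\qquad w_q|_\varSigma=0,
\end{equation}
where $[C_\nu]_{1/2+\ve}\ls1$ and
\begin{equation}\label{wb}
\begin{gathered}
f_0=O_0(0),\quad\p_1f_0=O_0(3/2),\quad w,\,C_\nu w^\nu,\,f_1,\,f_2=O_0(1),\\
\p_1w_q,\ \p_1(N\cdot w_v)=O_0(2),\quad\p_1^2w_q=O_0(3).
\end{gathered}
\end{equation}
The bounds on $w_q=\delta(Zq)$ are Lemma \ref{null}(b), and the bound on $N\cdot w_v$ comes from the first equation of \eqref{weq}. By \eqref{Wcrude} and \eqref{dot}, $w-\delta W=\cR$.

\smallskip
{\it Step 3.} We pass to coordinates that are orthogonal at the boundary. Let $\beta=-\nabla'\vp/|N|^2$, and let $\beta_{y_1}$ be its mollification in $x'$ at scale $y_1$. Let $\chi$ be a cut-off equal to $1$ near $0$. Define $\varXi(t,\cdot):\varOmega\to\varOmega(t)$ by
\[
\varXi'=y'+y_1\chi(y_1)\beta_{y_1}(t,y'),\qquad\varXi_1=y_1+\vp(t,\varXi').
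\]
We have $|\bp^2\vp|\ls1$ and $|\bp^3\vp|\ls\la$. So $\varXi$ is a diffeomorphism if the support of $\chi$ is small, independently of $n$. The matrix $\mathsf M=D_y\varXi$ and its inverse are uniformly Lipschitz in $(t,y)$, and $|\nabla_y\p\mathsf M|\ls\la$. Moreover $\mathsf M^{\mathsf T}N=e_1$ everywhere, and $\p_1\varXi=N/|N|^2$ on $\varSigma$.

Put $\mathsf J=\det\mathsf M$ and $P={\rm diag}(1,\mathsf M/\mathsf J,\mathsf M/\mathsf J,1)$, and write $w=P\hat w$ in the new variables. Multiplying \eqref{weq} by $\mathsf JP^{\mathsf T}$ and using the Piola identity, we get
\begin{equation}\label{hat}
\sum_\nu\hat A_\nu Z_\nu\hat w+(\nabla_y\cdot\hat w_v,\nabla_y\hat w_q,0,0)=\hat f,\qquad\hat A_\nu=\mathsf JP^{\mathsf T}A_\nu P .
\end{equation}
In $\hat f$, the function $f_2$ appears only in the equation for $\hat w_{v_1}$, and $\p_1f_0$ becomes $\nabla_y\cdot(\mathsf J\mathsf M^{-1}e_1f_0)$. There is also a new term $\hat C\hat w$ with $|\hat C|\ls1$ and $|\nabla_y\hat C|\ls\la$.

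Extend $\hat w_{v_1},\hat w_{H_1}$ evenly to $y_1<0$, and all other components oddly. On $\varSigma$ this symmetry changes the sign of $w_q$, $w_S$ and the tangential parts of $w_v,w_H$, and it fixes their normal parts. It preserves the forms $A_0$ and $A_1$, because $H\cdot N=0$. The fields $Z_\nu$ are tangent to $\varSigma$. Hence the reflected system is symmetric hyperbolic, its principal coefficients are Lipschitz in $y$, and $\hat A_0$ is also Lipschitz in $t$. Since $\hat w_q$ and $\hat w_{v_1}$ are continuous across $\varSigma$, \eqref{hat} holds in $\mathbb R\times\mathbb T^{d-1}$.

\smallskip
{\it Step 4.} Fix $0<\theta<\frac12$. Both extensions, and the change of variables, are bounded on $H^\theta$. Let $\varLambda=\langle D_y\rangle^\theta$. We use the commutator estimate
\[
\|[\varLambda,B]f\|_{L^2}\ls\|B\|_{W^{1,\infty}}\|f\|_{H^{\theta-1}}
\]
(see \cite[\S\S3.6, 4.1]{Tay}), and we express $\p_t\hat w$ by the equation. This yields
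\[
\frac d{dt}\langle\hat A_0\varLambda\hat w,\varLambda\hat w\rangle\le C\big(\|\hat w\|_{H^\theta}^2+\|\hat f\|_{L^2}^2\big)+2\langle\hat f,\varLambda^2\hat w\rangle .
\]
We have $\|\hat f\|_{L^2}\ls\la^{3/2-r+\ve}$. The terms $\cR$, $C_\nu w^\nu$ and $\hat C\hat w$ have $H^\theta$ norm $\ls\sum_\nu\|w^\nu\|_{H^\theta}+\la^{3/2-r+\ve}$. The odd extension of $\hat w_q$ lies in $H^2$. By \eqref{wb}, the other terms contribute at most a constant times
\[
\|f_0\|_{L^2}\|w_q\|_{H^2}+\|f_1\|_{L^2}\|w_q\|_{H^1}+\|f_2\|_{L^2}\|N\cdot w_v\|_{H^1}\ls\la^{3-2r+\ve}.
\]
By \eqref{Lhyp} and $r>d/2+1$, we have $\|\p_t^j\delta W(0)\|_{H^l}\ls\la^{j+l+1-r}$. Gr\"onwall's inequality for the pair $(w^0,w^1)$ now gives $\|\delta W\|_{(\theta)}\ls\la^{3/2-r+\ve}$. As $\theta<\frac12$ is arbitrary, Lemma \ref{free} completes the proof.
\end{proof}

\subsection{The Taylor Coefficient}

\begin{lemma}\label{rell}
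$\|\p_1\delta(Z_0q)\|_{L^2((0,T)\times\varSigma)}\ls\la^{2-r+\ve}$.
\end{lemma}

\begin{proof}
Let $\sq=\delta(Z_0q)$ and $\sd=\delta\vartheta$. Both are $O_0(1)$ and, by Lemma \ref{refl}, $O_{1/2}(3/2)$. By Lemma \ref{null}(b), $\p_1\sq$ is $O_0(2)$ and $O_1(3)$, hence $O_{1/2}(5/2)$. We have
\[
Z_0\Delta^\vp q=\Delta^\vp Z_0q-\p_i^\vp(\p_i^\vp v\cdot\nabla^\vp q)-\p_i^\vp v_j\,\p_j^\vp\p_i^\vp q.
\]
So applying $Z_0$ to \eqref{ell} and \eqref{cusp}, and using Lemma \ref{null} and \eqref{MA}, gives
\[
\Delta^\vp Z_0q+\rho Z_0^2\vartheta\in g\cdot\p_1Z_0U+\p_1\cA_1+\cA_2,\qquad Z_0^3q\in\Box\vartheta+\cB_{5/2},
\]
with $g\in\cN$ and $\Box=\rho^2c^2Z_1^2-\varkappa Z_0^2$. Taking differences with \eqref{P}, \eqref{Z} and \eqref{Wcrude}, we find
\begin{gather}
\Delta^\vp\sq+\rho Z_0^2\sd=g\cdot\p_1\delta(Z_0U)+\p_1f+O_0(2),\qquad f=O_0(1),\label{R1}\\
Z_0^2\sq=\Box\sd+O_{1/2}(5/2).\label{R2}
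\end{gather}

Integrals are taken over $(0,T)\times\varOmega$, and $\approx$ means equality up to $O(\la^{4-2r+\ve})$. On the half-line we have $|\int F\,\p_1G|\ls\|F\|_{H^{1/2}}\|G\|_{H^{1/2+\ve}}$. Hence
\begin{equation}\label{pair}
\int F\,\p_1G\approx0\qquad\text{if }F=O_{1/2}(k),\ G=O_{1/2}(4-k)\text{ vanish at infinity},
\end{equation}
and the same bound holds at each fixed time. For $F,G\in\{\sq,\sd\}$ and smooth $\beta=\beta(U)$ it follows that
\begin{equation}\label{sym}
\int\beta Z^2F\,\p_1G\approx\int F\,\p_1(\beta Z^2G).
\end{equation}
Indeed, integrate the tangential field $Z$ by parts twice and commute it with $\p_1$. The errors, including those at $t=0$ and $t=T$, are integrals of $ZF\,\p G$, $F\,\p ZG$ and $F\,Z^2G$ with coefficients in $\cM$. They are covered by \eqref{pair} or by the Cauchy--Schwarz inequality.

Put $I=\int\sd\,\p_1(\rho Z_0^2\sq)$. Since $Z_0^2\sq=0$ on $\varSigma$, \eqref{R2}--\eqref{sym} give
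\[
I=-\int\rho Z_0^2\sq\,\p_1\sd\approx-\int\rho\,\Box\sd\,\p_1\sd\approx-\int\sd\,\p_1(\rho\,\Box\sd)\approx-I.
\]
Thus $\int\rho Z_0^2\sd\,\p_1\sq\approx I\approx0$. Now multiply \eqref{R1} by $\p_1\sq$. As $\sq|_\varSigma=0$, we have
\[
\int\Delta^\vp\sq\,\p_1\sq=-\frac12\int_0^T\!\!\int_\varSigma|N|^2|\p_1\sq|^2,\qquad\int\p_1f\,\p_1\sq\approx-\int_0^T\!\!\int_\varSigma f\,\p_1\sq,
\]
and the other terms are $\approx0$. Since $f=O_{1/2}(2)$, its trace has norm $\ls\la^{2-r+\ve}$. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{The Normal Derivative}

\begin{lemma}\label{normal}
$\p_1U\in\cB_2$.
\end{lemma}

\begin{proof}
{\it Step 1.} Let $\check U=(q,v\cdot N,v',H,S)$ and $V=\p_1\check U$, so that $\p_1U=P(N)V$ with an invertible matrix $P(N)$. Apply $P(N)^{\mathsf T}\p_1$ to $\cL U=0$. With $\check A_\nu=P(N)^{\mathsf T}A_\nu P(N)$, we find that
\[
\check\cL V:=\sum_\nu\check A_\nu Z_\nu V+(\nabla\cdot V_v,\nabla V_q,0,0)
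\]
is a polynomial in $V$ with coefficients in $\cB_2$. Since $V\in\cB_{2+\eta}$, \eqref{P} and \eqref{Z} give
\begin{equation}\label{Veq}
\check\cL\,\delta V=C\,\delta V+O_{1/2}(2),\qquad[C]_{1/2+\ve}\ls1.
\end{equation}

Take $j\in C_c^\infty(0,1)$ with $\int j=1$ and $\int yj=0$. For $0<h\le1$ let
\[
J_hf=\int j(y)f(x_1+hy)\,dy,\qquad P_h=J_h-J_{2h}.
\]
Then $P_h=hP_h'\p_1$, where $P_h'$ is an operator of the same kind whose kernel has mean zero. For $0<\theta<\frac12$,
\[
\|f\|_B:=\|f\|_{L^2}+\sup_hh^{-\theta}\|f(\cdot+he_1)-f\|_{L^2}\sim\|f\|_{L^2}+\sup_hh^{-\theta}\|P_hf\|_{L^2}.
\]
This follows, as in \cite{Ry}, from $f=J_1^2f+\sum_h(J_h+J_{2h})P_hf$, where $h=2^{-1},2^{-2},\dots$. By interpolation, $C$ is a uniformly bounded multiplier for this norm. Integration by parts in $y$ gives
\[
\|[P_h,A]\p_1f\|_{L^2}\ls h^\theta\|\p_1A\|_{L^\infty}\|f\|_B.
\]
We apply this with $f=\delta V$, and with $f=\bp\delta\check U=O_{1/2}(2)$ minus its limit at infinity. The $L^2$ energy identity for $P_h$ applied to \eqref{Veq} then yields
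\begin{equation}\label{Ph}
\|P_h\delta V(t)\|_{L^2}^2\ls h^{2\theta}\Big(\la^{4-2r+\ve}+\int_0^t\|\delta V\|_B^2\Big)+h\Big|\int_0^t\!\!\int_\varSigma P_h'\p_1^2\delta q\ P_hz\Big|,\qquad z=\p_1\delta\zeta_0 .
\end{equation}

\smallskip
{\it Step 2.} We show that the last integral is $O(\la^{4-2r+\ve})$, uniformly in $h$. From $\p_1\zeta_0=\vartheta-\nabla'\cdot v'$ and Lemma \ref{refl} we get
\[
Z_0\p_1\zeta_0=Z_0\vartheta-\nabla'\cdot Z_0v'+\sum_{i\ge2}(\p_iv'\cdot\nabla'+\p_i\zeta_0\,\p_1)v_i\in\cB_{5/2}.
\]
So $z$ is $O_0(1)$ and $O_{1/2}(7/4)$, and $Z_0z=O_{1/2}(5/2)$. By \eqref{ell}, $\p_1^2q=Z_0F_1+F_2+F_3$ with
\[
F_1=-\frac{\rho\vartheta}{|N|^2}\in\cA_1\cap\cB_{3/2},\qquad F_2\in\cB_{2+\eta},\qquad F_3=\frac{2\nabla'\vp\cdot\nabla'\p_1q-\Delta'q}{|N|^2}\in\cC_1(3).
\]
The $L^2(\varSigma)$ norms of $P_hf$ and $P_h'f$ are bounded by a constant times each of
\[
\|f\|_{(1/2+\ve)},\qquad h^{-1/2}\|f\|_{L^2},\qquad h^{1/2}\|\p_1f\|_{L^2},\qquad\|\sigma^{-1/2}f\|_{L^2}.
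\]
The first bound handles $F_2$, since $2+\eta+\frac74\le4$. The second and third handle $F_3$.

For $F_1$, \eqref{Z} allows us to replace $\delta(Z_0F_1)$ by $Z_0\delta F_1$. Let $\bar Z=\p_t+v'|_\varSigma\cdot\nabla'$, which commutes with $P_h$ and $P_h'$. If $f=O_0(1)$, then
\[
\|\sigma^{-1/2}(Z_0-\bar Z)f\|_{L^2}\ls\|(\nabla'f,\omega\p_1f)\|_{L^2}\ls\la^{2-r+\ve}.
\]
We may therefore replace $Z_0$ by $\bar Z$, integrate $\bar Z$ by parts on $(0,t)\times\varSigma$, and return to $Z_0$. The main term that remains is the integral of $P_h'\delta F_1\,P_hZ_0z$. Its factors have orders $\frac32$ and $\frac52$, which proves the claim.

Divide \eqref{Ph} by $h^{2\theta}$, take the supremum over $h$, and apply Gr\"onwall's inequality. We get $\|\delta V\|_B\ls\la^{2-r+\ve}$ for every $\theta<\frac12$. By Lemma \ref{free}, $V\in\cB_2$, and so $\p_1U\in\cB_2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lip}]
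We now have $\p U\in\cB_2$, and Lemma \ref{free}(b) gives the bounds on $\delta U$. On $\varSigma$ we have $Z_0a=\p_1Z_0q-\p_1v\cdot\nabla^\vp q$, and the last term lies in $\cA_1\subset\cB_2$. By Lemma \ref{rell}, $\delta(Z_0a)$ has $L^2((0,T)\times\varSigma)$ norm $\ls\la^{2-r+\ve}$. We apply Bernstein's inequality to the $x'$-frequencies below $\la^{1+\ve}$. The higher frequencies are negligible by temperateness.
\end{proof}

\section{Construction of Solutions}\label{sec5}

Fix $s$ as in Theorem \ref{thm1}, and fix $\eta>0$ with
\[
\eta\le\min\{\tfrac14,\ \tfrac12(s-s_*),\ {\rm dist}(s-\tfrac12,\mathbb Z)\}.
\]
Let $d_l$ be the $H^s$ norms of the Littlewood--Paley pieces of a fixed linear extension of $X^{\rm in}-\bar X$. Define the frequency envelope
\[
c_n=2^{-n\eta/2}+\sup_l2^{-|n-l|\eta/2}d_l .
\]
As an element of $\ell^2$, it depends continuously on $X^{\rm in}\in\bar X+H^s$.

\subsection{Approximation of the Data}

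\begin{lemma}\label{data}
There are smooth data $X_n^{\rm in}$, $n\ge0$, converging to $X^{\rm in}$ in $H^s$, with $a\ge\kappa_0/2$ and with values in a prescribed neighborhood of $\mathcal K$, whose formal time derivatives satisfy
\begin{equation}\label{databd}
\|\p_t^j\delta(X-\bar X)_n|_{t=0}\|_{H^l}\ls c_n\la^{j+l-s}\qquad\text{for all }j,l.
\end{equation}
The constants are uniform over the data in Theorem \ref{thm1}.
\end{lemma}

\begin{proof}
It suffices to treat $n\ge n_0$, with $n_0$ large, and then to shift the index. Let $S_n'$ be a smooth frequency cut-off on $\mathbb T^{d-1}$, equal to $1$ for frequencies up to $\la$ and to $0$ beyond $2\la$. Let $S_n^1f=\int j(y)f(x_1+y/\la)\,dy$, where $j$ is a Schwartz function supported in $[0,\infty)$, with integral $1$ and all higher moments zero (see \cite{Ry}). Put $S_n=S_n'S_n^1$.

For functions in $H^l(\varOmega)\oplus H^l(\varSigma)$, write $F\in\mathcal I_k$ if $\|\delta F_n\|_{H^l}\ls c_n\la^{l+k-s}$ for all $l$. Then $(S_nX^{\rm in})\in\mathcal I_0$. Traces map $\mathcal I_k$ to $\mathcal I_{k+1/2}$. Since $s>d/2+1$, we have $\mathcal I_i\mathcal I_k\subset\mathcal I_{i+k-1}$ for $i,k\ge1$. By induction, any sequence of data in $\mathcal I_0$ has $\p_t^jX|_{t=0}\in\mathcal I_j$, which is \eqref{databd}. It remains to restore the constraints and the compatibility conditions by corrections that are \emph{small}, meaning $O(c_n\la^{l-s})$ in each $H^l$.

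\smallskip
{\it Step 1: the constraints.} We omit the superscript ``in'' and let $\vp_n=S_n'\vp$. The field $B=(H\cdot N,H')$ is divergence free and $B_1|_\varSigma=0$. So $S_nB$ is divergence free, and $S_nB_1$ has mean zero in $x'$. Let $\pi_n$ be the decaying harmonic function with $\p_1\pi_n=S_nB_1$ on $\varSigma$. Then
\[
\|\nabla\pi_n\|_{L^2}^2=\int_\varOmega S_n'(S_n^1-1)B\cdot\nabla\pi_n .
\]
As $N$ does not depend on $x_1$, we have $\|(S_n^1-1)B\|_{L^2}\ls c_n\la^{-s}$. The harmonic function $\pi_n$ has tangential frequencies at most $2\la$, so $\nabla\pi_n$ is small.

Define $H_n$ by $(H_n\cdot N_n,H_n')=S_nB-\nabla\pi_n$. Both constraints hold. Up to small terms, $S_nH-H_n$ equals $e_1$ times
\[
S_n'(h\cdot\nabla'\vp)-S_n'h\cdot\nabla'S_n'\vp,\qquad h=S_n^1(H'-\bar H').
\]
Split $h$ and $\vp$ into low and high parts with $S_{n-3}'$. The product of the low parts contributes zero. The part $h_{\rm high}$ contributes $O(\|h_{\rm high}\|_{L^2})$ in $L^2$. The rest is $[S_n',h_{\rm low}]\cdot\nabla'\vp_{\rm high}$, whose $L^2$ norm is $\ls\|\nabla'h\|_{L^2_{x_1}L^\infty_{x'}}\|\vp_{\rm high}\|_{L^2}$. The expression is thus $O(c_n\la^{-s})$ in $L^2$. Its tangential frequencies are $O(\la)$, and $\|\p_1^lh\|_{L^2}\ls c_n\la^{l-s}$ for large $l$. So it is small.

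\smallskip
{\it Step 2: compatibility.} We modify only $q$ and $v_1$. On $\varSigma$, $\p_t^jU$ equals $(-A_0^{-1}B_N)^j\p_1^jU$ plus terms that involve only $\vp$, the traces of $\p_1^iU$ with $i<j$, and their tangential derivatives. There $A_0^{-1}B_N$ maps the pair $(V_q,N\cdot V_v)$ to $(\varkappa N\cdot V_v,\tau|N|^2V_q)$. Hence $g_j:=\p_t^jq|_\varSigma$ is affine in $\p_1^jq$ for even $j$, and in $\p_1^jv_1$ for odd $j$. The coefficient $\gamma_j$ is a nonvanishing smooth function of $(U,N)$.

Suppose that the conditions of order less than $j$ have been achieved by small corrections. Then $g_j\in\mathcal I_{j+1/2}$, and we claim that
\[
\|g_{j,n}\|_{H^l(\varSigma)}\ls c_n\la^{l+j+1/2-s}.
\]
If $l+j+\frac12>s$, sum the differences up to $n$. If $l+j+\frac12<s$, then $g_{j,n}\to0$ because $X^{\rm in}$ is admissible, and we sum the differences beyond $n$. Now subtract
\[
\frac{x_1^j}{j!}\,\chi(L_j\la x_1)\,\frac{g_{j,n}}{\gamma_{j,n}}
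\]
from $q_n$ (even $j$) or $v_{1,n}$ (odd $j$), where $\chi\in C_c^\infty$ equals $1$ near $0$. This correction is small. It achieves the condition of order $j$ and preserves those of lower order. The traces $g_{j,n}$ do not depend on the numbers $L_i$. We can therefore choose $L_j\ge1$, independently of $n$, so that the correction has $H^l$ norm at most $2^{-j}c_n\la^{l-s}$ for $l\le j$. The sum of all the corrections is then small.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}

Let $X_n$ be the smooth solutions with data $X_n^{\rm in}$, and let $r=s_*+2\eta\le s$.

\smallskip
{\it Step 1: uniform bounds.} Fix $n_*$. Consider an interval $[0,T']\subset[0,T]$ on which $X_0,\dots,X_{n_*}$ exist, take values in a fixed compact neighborhood of their initial ranges, and satisfy $a_n\ge\kappa_0/4$ and
\begin{equation}\label{boot}
\begin{aligned}
\|\delta X\|_j&\le K\la^{j+\eta-r}\quad(j\le18),&\|\p_1\delta U\|_{(1/2)}&\le K\la^{2+\eta-r},\\
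\|\D^\gamma\p_1\delta U\|_{L^\infty}&\le K\la^{|\gamma|-\eta}\quad(|\gamma|\le1),&\|\delta(Z_0a)\|_{L^1(0,T';L^\infty)}&\le K\la^{-\eta}.
\end{aligned}
\end{equation}
By \eqref{databd} we can fix $K$, independently of $n_*$, so that \eqref{boot} holds at $t=0$ with $K/4$.

Proposition \ref{high}, with $r-\eta$ in place of $r$, gives $\|X_n-\bar X\|_{19}\ls\la^{19-r}$. Proposition \ref{stab} gives $\|\delta X\|_0\ls c_n\la^{-s}$. By Lemma \ref{weights}, $\|\delta X\|_j\ls\la^{j-r}$ for $j\le19$. Repeating this with $m=20,21,\dots$ gives the same bound for every $j$. So Proposition \ref{lip} applies, and \eqref{boot} holds with $K$ replaced by $C(K)\la^{-\eta/2}$.

This improves $K$ to $K/2$ for $n\ge n_1(K)$. For $n<n_1$, the quantities in \eqref{boot} differ from their initial values by $O(T)$, so $K$ improves to $K/2$ if $T$ is small. Also $|U_n(t)-U_n(0)|\ls T$ and
\[
|a_n(t)-a_n(0)|\ls\sum_l2^{-l\eta}\min\{1,2^lT\}\ls T^\eta.
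\]
By continuity and Proposition \ref{smooth}, all the $X_n$ exist and satisfy these bounds on an interval $[0,T]$ that is independent of $n_*$.

\smallskip
{\it Step 2: existence and uniqueness.} By Proposition \ref{lip} and $\vp\in\cB_0$, the sequence $U_n$ converges in $C^1$ and $\vp_n$ converges in $C^2$. The limit $X$ solves \eqref{NP}, and it inherits \eqref{strong} and $a\ge\kappa_0/4$. Proposition \ref{stab} with $\varpi=1$ gives (b).

\smallskip
{\it Step 3: regularity.} Suppose that $\|\delta X\|_j\ls\la^{j-r'}$ for all $j$, where $s_*+\eta\le r'<s$ and $2r'\notin\mathbb N$. As in Step 1, Propositions \ref{stab} and \ref{high} improve the bound to $c_n\la^{j-s}+\la^{j-r'-\eta}$. After finitely many steps we can take $r'>s-\eta/2$. Since $c_n\ge\la^{-\eta/2}$, we obtain
\[
\|\delta X_n\|_j\ls c_n\la^{j-s}\qquad\text{for all }j.
\]
It follows that, for $j<s$,
\begin{equation}\label{tail}
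\sup_t\|\p_t^j(X-X_n)\|_{\cH^{s-j}\times H^{s-j}}\ls\ve_n:=\Big(\sum_{l\ge n}c_l^2\Big)^{1/2}.
\end{equation}
For $s\notin\mathbb N$ this is the $J$-method of interpolation. For $s\in\mathbb N$ it follows from the almost orthogonality $|\langle f,g\rangle_{\cH^k}|\ls\|f\|_{\cH^{k+1}}\|g\|_{\cH^{k-1}}$, $k\ge1$, given by Lemma \ref{weights}. This proves (a).

\smallskip
{\it Step 4: continuity.} Let $X^{(k)}$ be solutions whose data converge to $X^{\rm in}$ in $H^s$. Their envelopes converge in $\ell^2$, so \eqref{tail} holds for all of them with one sequence $\ve_n\to0$. Proposition \ref{stab} shows that $X^{(k)}-X\to0$ in $C([0,T];L^2)$. Hence
\[
\limsup_k\sup_t\|X_n^{(k)}-X_n\|_j\ls\ve_n\la^{j-s}
\]
for $j=0$ and for $j\ge s+1$. By interpolation and \eqref{tail}, $\limsup_k\sup_t\|X^{(k)}-X\|_{\cH^s\times H^s}\ls\ve_n$. Letting $n\to\infty$ gives (c).\qed

\section{Nonexistence below the Threshold}\label{sec6}

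This section contains the proof of Theorem \ref{thm2}.

\subsection{The Data}

Since $\mathcal U$ is open, it contains a state with $p<0$. After a change of the units of density and time, it contains a state $U_c$ with $q=0$, $v=0$, $H=e_2$, $\rho=1$ and $p=-\frac12$. Let $c$ be the sound speed at $U_c$. The cusp speed is
\[
\gamma=c/\sqrt{1+c^2}\in(0,1).
\]
Let $q^0(x_1)\ge0$ be smooth, equal to $x_1$ on $[0,1]$ and constant for $x_1\ge2$. Consider the datum with $\vp=0$, $v=0$, $H=(1+2q^0)^{1/2}e_2$, and $p,S$ as in $U_c$. Its value at infinity is $\bar U$. For $x_1<1$ it has the explicit solution $\vp=-t^2/2$, $v=-te_1$, with the other unknowns unchanged. By finite speed of propagation, this glues with the classical solution of the interior Cauchy problem. We obtain a smooth solution $X^0$ with $a=1$.

For large $k$ put
\[
\la=2^{k^2},\qquad\epsilon=8^k\la^{-3/2},\qquad x^k=2^{-k}e_2\in\varSigma .
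\]
Choose $\phi\in C_c^\infty(-1,1)$, and choose $\varPhi\in C_c^\infty(\mathbb R^d)$, independent of $y_1$ near $y_1=0$, with $\int\varPhi(ye_2)\phi'''(y)\,dy=1$. The $k$th perturbation of the datum is
\[
v_2^k=\epsilon\,\varPhi(\la(x-x^k)),\qquad v_1^k=-\gamma^2x_1\p_2v_2^k,\qquad q^k=x_1^2\,\mathcal P(\nabla'v_2^k),
\]
where $\mathcal P$ is a quadratic form. The unknowns $H$, $S$ and $\vp$ are not changed.

By \eqref{cusp}, $Z_0q=0$ on $\varSigma$ at $t=0$. By \eqref{ell}--\eqref{cusp}, $Z_0^2q$ equals $\varkappa\p_1^2q^k$ there, plus a fixed polynomial of degree two in $\nabla'v_2^k$. This polynomial vanishes at zero, and it is even by time reversibility. So $\mathcal P$ can be chosen to make $Z_0^2q=0$ on $\varSigma$.

The perturbations have disjoint supports and $H^s$ norms $O(8^k\la^{s-s_*})$. Adding all of them for $k\ge k_0$, with $k_0$ large, we obtain a datum that is admissible for every $s\in(d/2+1,s_*)$.

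\subsection{Proof of Theorem \ref{thm2}}

Suppose that a Lipschitz solution $X$ exists. Constants may depend on $X$, but not on $k$. Let
\[
T=4^{-k},\qquad h=T\epsilon,\qquad\mu=(\epsilon/\la)^{1/2},
\]
so that $\la^{-2}\le h\le\epsilon\le\mu\le\la^{-1}$ for large $k$. We work on $[0,T]$. Apply Proposition \ref{stab} to $X^0$ and $X$ with the weight $(2^{-k-2}-|x'-x^k|-Ct)_+$. This gives
\begin{equation}\label{locst}
\|(U-U^0)(t)\|_{L^2(|x'-x^k|<2^{-k-3})}\ls\epsilon\la^{-d/2}.
\end{equation}

{\it Step 1: a thin tube.} We return to the physical variables and pass to the frame that moves with velocity $-te_1$. This adds $e_1$ to the right side of the momentum equation in \eqref{lag}. The entropy is constant.

The flow $\varXi(t,y)$ of $v$ is bi-Lipschitz and preserves the free boundary. For almost every $y$, the vectors $b(t,\varXi)$ and $b(0,y)\cdot\nabla_y\varXi$ solve the same linear differential equation, so they agree. By continuity, the field line $\varGamma(t,\varsigma)=\varXi(t,x^k+\varsigma e_2)$ on the boundary satisfies $\p_t\varGamma=v$ and $\p_\varsigma\varGamma=b$.

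We use the bi-Lipschitz coordinates $x=\varGamma(t,\varsigma)+z$, where $z\perp e_2$ ranges over a cone about $e_1$. The cone is chosen so narrow that $x$ lies in the fluid. Then $Z_0=\p_t+O(|z|)\nabla_x$ and $Z_1=\p_\varsigma+O(|z|)\nabla_x$.

Put $u=U-U_c$. For $|z|\le\mu$, $u$ differs by $O(\mu)$ from the function in \eqref{locst}, and its oscillation in $z$ is $O(\mu)$. Therefore, for all $t\le T$ and $|z|\le\mu$,
\begin{equation}\label{ms}
\la\int_{|\varsigma-\gamma t|<1/\la}|u|^2\,d\varsigma\ls\mu^2+\epsilon^2(\la\mu)^{1-d}=\mu^2\big(1+(\la\mu)^{3-d}\big)\ls\mu^2.
\end{equation}
From now on $|z|\le h$, and $\perp$ denotes the components orthogonal to $e_2$. Since $U$ is Lipschitz, the equations give
\begin{gather}
\p_tb=\p_\varsigma v+O(h),\label{t1}\\
\nabla_zq=e_1+\p_\varsigma H_\perp-\p_tv_\perp+O(|u|+h),\label{t2}\\
\nabla_z\cdot H_\perp=-\p_\varsigma H_2+O(|u|+h),\qquad\nabla_z\cdot v_\perp=-\p_tH_2+O(|u|+h).\label{t3}
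\end{gather}
They also give $Z_0(b\cdot v)=Z_1(\frac12|v|^2-\mathfrak h(p))+b_1$, where $\mathfrak h'=\tau$. Up to $O(|u|^2)$,
\begin{equation}\label{alg}
p+\tfrac12=\gamma^2(q-b_2+1),\qquad H_2-1=\gamma^2(b_2-1)+(1-\gamma^2)q .
\end{equation}
Hence $R=b\cdot v-\gamma(b_2-1)$ satisfies
\begin{equation}\label{t4}
(\p_t+\gamma\p_\varsigma)R=\p_\varsigma\big(-\gamma^2q+O(|u|^2)\big)+b_1+O(h).
\end{equation}
Define the moments
\[
F^{(j)}(t,z)=\la\int F\,\phi^{(j)}\big(\la(\varsigma-\gamma t)\big)\,d\varsigma,
\]
where $\phi^{(j)}$ is the $j$th derivative of $\phi$. Then
\[
(\p_\varsigma F)^{(j)}=-\la F^{(j+1)},\qquad(\p_tF)^{(j)}=\p_tF^{(j)}+\gamma\la F^{(j+1)}.
\]
Constants have zero moments for $j\ge1$. By \eqref{ms}, terms $O(|u|)$ have moments $O(\mu)$, and terms $O(|u|^2)$ have moments $O(\epsilon/\la)$.

\smallskip
{\it Step 2: the wave persists on the boundary.} By \eqref{t4},
\begin{equation}\label{Rm}
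R^{(j)}(t,z)-R^{(j)}(0,z)=\int_0^t\big(\gamma^2\la q^{(j+1)}+b_1^{(j)}\big)\,dt'+O(T\epsilon).
\end{equation}
By continuity this holds also at $z=0$, where $q=0$. Subtracting the relation at $z=0$ and using the Lipschitz bound, we get
\begin{equation}\label{qsmall}
\int_0^tq^{(j)}\,dt'=O(h/\la)\qquad\text{for }j\ge1 .
\end{equation}
The first components of \eqref{t1}--\eqref{t2}, together with $\p_\varsigma H_1=\p_\varsigma b_1+O(|u|)$, give
\[
(1-\gamma^2)\la b_1^{(3)}=-\p_{z_1}q^{(2)}+\p_t\big(\gamma b_1^{(2)}-v_1^{(2)}\big)+O(\mu).
\]
Integrate in time, and average in $z$ against a smooth probability density at scale $h$ supported in the open cone. By \eqref{qsmall}, the average of $\int_0^tb_1^{(3)}$ is $O(\la^{-2})$. So $\int_0^tb_1^{(3)}=O(h)$ at $z=0$. Since $R^{(3)}(0,0)=\epsilon$, \eqref{Rm} at $z=0$ and the Lipschitz bound yield
\begin{equation}\label{sig}
R^{(3)}(t,z)=\epsilon+O(T\epsilon).
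\end{equation}

\smallskip
{\it Step 3: the transverse equations.} Let $\langle\cdot\rangle$ denote the average in $z$ used above, followed by an average in $t$ against a smooth probability density at scale $T$ supported in $(0,T)$. By \eqref{qsmall}, $\langle q^{(j)}\rangle=O(\epsilon/\la)$ for $j\ge1$. The second component of \eqref{t1} gives
\[
\langle\gamma b_2^{(3)}+v_2^{(3)}\rangle=O\big(\mu/(T\la)\big)=o(\epsilon).
\]
Since $R=v_2-\gamma(b_2-1)+O(|u|^2)$, \eqref{sig} and \eqref{alg} imply
\[
\langle H_2^{(3)}\rangle=-\tfrac12\gamma\epsilon+o(\epsilon).
\]
On the other hand, \eqref{t2}--\eqref{t3} give
\begin{gather*}
\nabla_zq^{(1)}=-\la\big(H_\perp^{(2)}+\gamma v_\perp^{(2)}\big)-\p_tv_\perp^{(1)}+O(\mu),\\
\nabla_z\cdot\big(H_\perp^{(2)}+\gamma v_\perp^{(2)}\big)=(1-\gamma^2)\la H_2^{(3)}-\gamma\p_tH_2^{(2)}+O(\mu).
\end{gather*}
Take the divergence of the first relation in the sense of distributions, insert the second, and average. Using \eqref{qsmall} once more, we obtain
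\[
(1-\gamma^2)\la^2|\langle H_2^{(3)}\rangle|\ls\frac{\epsilon}{\la h^2}+\frac\mu{Th}+\frac{\la\mu}T\ls\frac1{\la T^2\epsilon}.
\]
Hence $\la^3\epsilon^2T^2\ls1$. But $\la^3\epsilon^2T^2=4^k$, which is a contradiction for large $k$.\qed

\begin{thebibliography}{99}
\bibitem{Al} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels. {\it Comm. Partial Differential Equations} 14 (1989), 173--230.
\bibitem{Chen} S. Chen, Initial boundary value problems for quasilinear symmetric hyperbolic systems with characteristic boundary. {\it Front. Math. China} 2 (2007), 87--102.
\bibitem{GKP} H. Goedbloed, R. Keppens, S. Poedts, {\it Magnetohydrodynamics of Laboratory and Astrophysical Plasmas}. Cambridge University Press, 2019.
\bibitem{HY} C. Hao, S. Yang, Hadamard well-posedness and nonuniform dependence for the incompressible free-boundary ideal MHD equations. arXiv:2610.26268.
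\bibitem{IPTT1} M. Ifrim, B. Pineau, D. Tataru, M. A. Taylor, Sharp Hadamard local well-posedness, enhanced uniqueness and pointwise continuation criterion for the incompressible free boundary Euler equations. {\it Ann. PDE} 11 (2025).
\bibitem{IPTT2} M. Ifrim, B. Pineau, D. Tataru, M. A. Taylor, Sharp well-posedness for the free boundary MHD equations. arXiv:2412.15625.
\bibitem{IT} M. Ifrim, D. Tataru, Local well-posedness for quasi-linear problems: a primer. {\it Bull. Amer. Math. Soc.} 60 (2023), 167--194.
\bibitem{JM} J. Jang, N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum. {\it Comm. Pure Appl. Math.} 68 (2015), 61--111.
\bibitem{LLT} I. Lasiecka, J.-L. Lions, R. Triggiani, Non homogeneous boundary value problems for second order hyperbolic operators. {\it J. Math. Pures Appl.} 65 (1986), 149--192.
\bibitem{LZ} H. Lindblad, J. Zhang, Anisotropic regularity of the free-boundary problem in compressible ideal magnetohydrodynamics. {\it Arch. Ration. Mech. Anal.} 247 (2023); arXiv:2106.12173.
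\bibitem{LuoZ} T. Luo, R. Zhang, Low regularity well-posedness of a free boundary problem for compressible liquids. arXiv:2609.40163.
\bibitem{OS} M. Ohno, T. Shirota, On the initial-boundary-value problem for the linearized equations of magnetohydrodynamics. {\it Arch. Ration. Mech. Anal.} 144 (1998), 259--299.
\bibitem{Ry} V. S. Rychkov, On restrictions and extensions of the Besov and Triebel--Lizorkin spaces with respect to Lipschitz domains. {\it J. London Math. Soc.} 60 (1999), 237--257.
\bibitem{Tay} M. E. Taylor, {\it Pseudodifferential Operators and Nonlinear PDE}. Birkh\"auser, 1991.
\bibitem{TW} Y. Trakhinin, T. Wang, Well-posedness of free boundary problem in non-relativistic and relativistic ideal compressible magnetohydrodynamics. {\it Arch. Ration. Mech. Anal.} 239 (2021), 1131--1176; arXiv:1912.11924.
\bibitem{TW2} Y. Trakhinin, T. Wang, Well-posedness for the free-boundary ideal compressible magnetohydrodynamic equations with surface tension. {\it Math. Ann.} 383 (2022), 761--808.
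\bibitem{Zhang} J. Zhang, Well-posedness and incompressible limit of current-vortex sheets with surface tension in compressible ideal MHD. arXiv:2312.11254.
\end{thebibliography}
\end{document}
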